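\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title[Regularity from a single time slice]{Regularity from a single time slice for the supercritical quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that local regularity of weak solutions to the quasi-geostrophic equation with dissipation $\Lambda^\ka$, $0<\ka<1$, is decided at a single instant. If a suitable weak solution is H\"older continuous of some order greater than $1-\ka$ near a point at one positive time, then it is smooth in space on a backward space-time cylinder at that point. It even suffices that the profile have a Taylor expansion of order greater than $(1-\ka)/\ka$ at that one point. No scale invariant bound is assumed at any other time. The main tool is a localized Carleman inequality, built from the two quadratic invariants of the equation, which carries regularity backward in time.
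\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the dissipative quasi-geostrophic equation
\begin{equation}\label{QG}
\partial_t\theta+u\cdot\nabla\theta+\Lambda^\ka\theta=0,\qquad u=\nabla^\perp\Lambda^{-1}\theta,
\end{equation}
on $\R^2$, where $\Lambda=(-\Delta)^{1/2}$, in the supercritical range $0<\ka<1$. Its scaling $\theta\mapsto\lambda^{\ka-1}\theta(\lambda x,\lambda^\ka t)$ preserves the seminorms of $\dot H^{2-\ka}$ and $\dot C^{1-\ka}$. The strongest known a priori bound is in $L^\infty$. This bound gives global regularity when $\ka=1$ \cite{CV,KNV}, but it is supercritical when $\ka<1$.

Data in $H^{2-\ka}$ give local strong solutions \cite{Mi}. Biswas \cite{Bi} proved that these belong to Gevrey classes. His result was extended to Besov spaces in \cite{BMS}, and Li \cite{Li} reached the optimal Gevrey exponent. Weak solutions exist globally \cite{Re} and are eventually smooth (see \cite{Si,CZV} and their references). Between these two regimes one has regularity criteria. Constantin and Wu \cite{CW} showed that a weak solution is smooth if it is bounded in $C^\sigma$, $\sigma>1-\ka$, on a time interval. Scale invariant and frequency localized criteria are in \cite{DP1,DP2,Dai,XHLW}. For $\ka$ near $1$, Colombo and Haffter \cite{CH} proved a local criterion and a partial regularity theorem. All of these criteria restrict the solution during an interval of time that precedes the possible singularity.

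The smoothing theorems of \cite{Bi,Li} pass regularity from one instant to later times. We prove that regularity also passes to \emph{earlier} times, locally in space and for weak solutions. If the single function $\theta(\cdot,t_0)$ is mildly regular near $x_0$, or just sufficiently regular at $x_0$, then $\theta$ is smooth on a cylinder $B(x_0,\rho)\times[t_0-\rho,t_0]$. Thus the singular points at time $t_0$ are exactly the points of the singular support of $\theta(\cdot,t_0)$. A solution cannot concentrate and then dissipate the concentration without leaving a trace, whatever the rate of concentration.

The closest results we know concern the Navier--Stokes equations. Escauriaza, Seregin and \v Sver\'ak \cite{ESS} used the profile at the blow-up time together with backward uniqueness; see also \cite{Se,AB}. Those arguments need a scale invariant bound before the blow-up time, at least along a sequence of times, in order to extract a limit of rescaled solutions. Here there is no such bound, and the rescaled solutions may be arbitrarily large.

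We replace compactness by the following observation. The nonlinearity in \eqref{QG} conserves both $\|\theta\|_{L^2}^2$ and $\|\theta\|_{\dot H^{-1/2}}^2$. Hence, formally, for every $\omega>0$,
\begin{equation}\label{idea}
\frac{d}{dt}\Big[e^{2\omega^\ka t}\int\Big(\frac\omega{|\xi|}-1\Big)|\hat\theta|^2d\xi\Big]
=2e^{2\omega^\ka t}\int\Big(\frac\omega{|\xi|}-1\Big)(\omega^\ka-|\xi|^\ka)|\hat\theta|^2d\xi\ \ge\ 0 .
\end{equation}
This bounds a solution by a weak norm of its final value plus a small multiple of its past, with no restriction on its size. That two invariants constrain the transfer to high frequencies is an old idea of Fj\o rtoft \cite{Fj}. It is related to the Dirichlet quotients of \cite{CFKM}, and it is applied to surface quasi-geostrophic turbulence in \cite{TB}. Our contribution is to localize \eqref{idea} around a smooth comparison function, on balls much larger than the dissipative scale, and to iterate it while the ratio of the two scales decreases. We also use De Giorgi's method as in \cite{CV}, and the commutator structure of the nonlinearity found in \cite{Re,Ma}.

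Section 2 contains the statements and Section 3 the tools. The backward estimate is proved in Section 4 and the regularity theorem in Section 5.

\section{Main Results}
Throughout, $0<\ka<1$ and
\[
\alpha=1-\ka/2,\qquad \alpha'=1-3\ka/4,
\]
so that $1-\ka<\alpha'<\alpha<1$. We fix a smooth radial $\chi$ with $0\le\chi\le1$, $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. We write $P_r=1-\chi(rD)$. Inequalities between values of bounded measurable functions are understood almost everywhere in space.

A \emph{suitable weak solution} on $[0,T]$ is a distributional solution
\[
\theta\in L^\infty(0,T;L^2\cap L^\infty)\cap L^2(0,T;H^{\ka/2}),
\]
weakly continuous from $[0,T]$ to $L^2$, such that
\begin{equation}\label{entropy}
-\iint\Phi(\theta)(\partial_t\varphi+u\cdot\nabla\varphi)+\int\la\Lambda^\ka\theta,\varphi\Phi'(\theta)\ra\,dt\le0
\end{equation}
for all smooth convex $\Phi$ and all $0\le\varphi\in C_c^\infty(\R^2\times(0,T))$. Vanishing viscosity limits with data in $L^2\cap L^\infty$ are suitable: after symmetrization, the pairing in \eqref{entropy} is a nonnegative double integral, to which Fatou's lemma applies, plus a term that converges. A strong solution on $[0,T)$, extended to $T$ by its weak limit, is also suitable. We put
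\[
M=1+\sup_t\big(\|\theta(t)\|_{L^2}+\|\theta(t)\|_{L^\infty}\big).
\]
For $0<t_0\le T$, the point $(x_0,t_0)$ is \emph{regular} if there is $\rho>0$ such that all space derivatives of $\theta$ are bounded on $B(x_0,\rho)\times[t_0-\rho,t_0]$. Otherwise it is \emph{singular}.

\subsection{A backward estimate}
The estimate involves two lengths. The first is the dissipative length $r$ attached to the time $\tau=r^\ka$. The second is a length $\ell\gg r$ above which the flow deforms little during that time. There is no upper bound on the amplitude $\mu$.

\begin{theorem}\label{thm:back}
Let $0<\delta<1$ and $0<\eta\le\ka/4$. There are $\gamma_0\in(0,1)$ and $R_0\ge1$, depending only on $\ka,\eta,\delta$, with the following property. Let $\theta$ be a suitable weak solution, $0<t_0\le T$ and $0<\gamma\le\gamma_0$. Let $r$ be sufficiently small in terms of $\ka,\eta,\delta,\gamma,M,t_0$, and let
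\[
\tau=r^\ka,\quad d=r^{\ka-2\eta},\quad \ep=\gamma R_0^{-\ka/2},\quad R_0r\le\ell\le2M\tau/\gamma,\quad\mu\ge\gamma .
\]
Assume that for $t\in[t_0-4\tau,t_0]$, $x\in B(x_0,d)$ and $y\in\R^2$,
\begin{gather}
|\theta(x,t)-\theta(y,t)|\le\gamma\frac\ell\tau\Big(1+\frac{|x-y|}\ell\Big)^\alpha,\label{hypa}\\
\ell^{-1}\|P_r\theta(t)\|_{L^2(B(x,\ell))}\le\mu r^{1-\ka},\label{hypb}
\end{gather}
and that for $x,y\in B(x_0,d)$,
\begin{equation}\label{hypc}
|\theta(x,t_0)-\theta(y,t_0)|\le\ep(r+|x-y|)^{1-\ka}.
\end{equation}
Then for $t\in[t_0-\tau,t_0]$, $x\in B(x_0,d/2)$ and $0<r'\le r$,
\begin{equation}\label{concl}
\osc_{B(x,\ell)}\theta(t)\le\delta\mu\frac\ell\tau,\qquad
\ell^{-1}\|P_{r'}\theta(t)\|_{L^2(B(x,\ell))}\le\delta\mu r^{1-\ka}.
\end{equation}
\end{theorem}

\subsection{Regularity from a single time slice}
\begin{theorem}\label{thm:main}
Let $0<\ka<1$ and $\beta>(1-\ka)/\ka$. There is $\ep_0=\ep_0(\ka,\beta)>0$ with the following property. Let $\theta$ be a suitable weak solution of \eqref{QG} and $0<t_0\le T$. Suppose that for some $\rho_0>0$, some $C_0<\infty$ and all $x,y\in B(x_0,\rho_0)$,
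\begin{equation}\label{slice}
|\theta(x,t_0)-\theta(y,t_0)|\le\ep_0|x-y|^{1-\ka}+C_0\big(|x-x_0|+|y-x_0|\big)^\beta .
\end{equation}
Then $(x_0,t_0)$ is regular. The size of the cylinder of regularity, and the bounds on it, depend only on $\ka,\beta,M,t_0,\rho_0,C_0$.
\end{theorem}

\begin{cor}\label{cor:equiv}
For a suitable weak solution and $0<t_0\le T$, the following are equivalent.
\begin{enumerate}
\item[(i)] The point $(x_0,t_0)$ is regular.
\item[(ii)] $\theta(\cdot,t_0)$ is $C^\infty$ near $x_0$.
\item[(iii)] $\theta(\cdot,t_0)$ is $C^\sigma$ near $x_0$ for some $\sigma>1-\ka$.
\item[(iv)] $\theta(\cdot,t_0)$ is $H^{2-\ka}$ near $x_0$.
\item[(v)] $\theta(x,t_0)=Q(x)+O(|x-x_0|^\beta)$ as $x\to x_0$, for some polynomial $Q$ and some $\beta>(1-\ka)/\ka$.
\end{enumerate}
In particular, if $\ka>1/2$, then $(x_0,t_0)$ is regular as soon as $\theta(\cdot,t_0)$ is Lipschitz at the single point $x_0$.
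\end{cor}

\begin{cor}\label{cor:blow}
Let $\theta$ be the strong solution with data in $H^{2-\ka}$, and suppose that its maximal time $T$ is finite. Then its singular points at time $T$ form the singular support of the weak limit $\theta(T)$, and
\[
\limsup_{y\to0}\frac{\|\theta(\cdot+y,T)-\theta(\cdot,T)\|_{L^\infty}}{|y|^{1-\ka}}\ge\ep_0(\ka,1/\ka).
\]
\end{cor}

\begin{rem}
The implication (iii)$\Rightarrow$(i) is the criterion of \cite{CW}, with the time interval reduced to one instant and the plane reduced to a ball. By (iv)$\Rightarrow$(ii), the critical regularity that \cite{Bi,Li} require of the \emph{initial} datum already forces smoothness when it is observed at a positive time.
\end{rem}

\begin{rem}
The exponent $1-\ka$ in \eqref{slice} is dictated by scaling. The exponent $(1-\ka)/\ka$ appears because fluid can travel a distance of order $r^\ka$ during the lifetime $r^\ka$ of a structure of size $r$. We do not know whether it can be lowered.
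\end{rem}

\begin{rem}
These results identify the singular set but do not decide whether it is empty. We do not settle the global regularity problem for \eqref{QG}.
\end{rem}

\section{Notation and Preliminaries}
We write $\|\cdot\|$ for the $L^2$ norm, $[\,\cdot\,]_\sigma$ for the H\"older seminorm, $B_\rho=B(0,\rho)$ and $\la x\ra=(1+|x|^2)^{1/2}$. Constants implied by $\lesssim$ depend only on $\ka$ and on the weight exponent $N$ below. We normalize the Fourier transform to be unitary.

\subsection{Littlewood--Paley decomposition and weights}
Let $\Delta_j=\chi(2^{-j}D)-\chi(2^{1-j}D)$ for $j\in\mathbb Z$. The inhomogeneous blocks are $\bar\Delta_0=\chi(D)$ and $\bar\Delta_j=\Delta_j$ for $j\ge1$. Fix a smooth radial symbol $J(\xi)\ge1$ that equals $|\xi|$ for $|\xi|\ge2$. We denote the multiplier by $J$ as well, and put $\|f\|_{H^s}=\|J^sf\|$.

For any real power $w$ of $\la x\ra$ one has the standard equivalence \cite[Chapter 4]{ET}
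\begin{equation}\label{wLP}
\|wf\|_{H^s}^2\simeq\sum_{j\ge0}2^{2js}\|w\bar\Delta_jf\|^2 .
\end{equation}
Let $m=\la x\ra^{-N}$, where $N\ge6$ is even, so that $m^{-1}$ is a polynomial. If $\mathcal T$ is a multiplier with a smooth symbol of order $s$, the Leibniz formula gives a finite sum
\begin{equation}\label{conj}
m\mathcal Tm^{-1}=\mathcal T+\la x\ra^{-1}\sum_ia_i(x)\mathcal T_i .
\end{equation}
Here the $\mathcal T_i$ are multipliers of order $s-1$, and the $a_i$ are bounded together with all their derivatives. In particular $\|m\nabla J^{-1}f\|_{L^p}\lesssim\|mf\|_{L^p}$ for each fixed $1<p<\infty$.

\begin{lemma}\label{lem:bil}
\emph{(a)} If $\la x\ra^{-1}W\in L^\infty$, then
\[
\|m\la x\ra^{-1}\,W\,\nabla J^{-1}W\|_{H^{-1/2}}\lesssim\|\la x\ra^{-1}W\|_{L^\infty}\|mW\|_{H^{-1/2}} .
\]
\emph{(b)} If $B$ is smooth, bounded, Lipschitz and divergence free, and $z\in L^2$, then
\[
|\la J^{-1}z,B\cdot\nabla z\ra|\lesssim\|\nabla B\|_{L^\infty}\|z\|_{H^{-1/2}}^2 .
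\]
\end{lemma}
\begin{proof}
(a) Normalize $\|\la x\ra^{-1}W\|_{L^\infty}=1$. Put $W_j=\bar\Delta_jW$, $V_j=\nabla J^{-1}W_j$ and $c_j=2^{-j/2}\|mW_j\|$. Then $|W_j|+|V_j|\lesssim\la x\ra$ and $\|mV_j\|\lesssim2^{j/2}c_j$. We estimate the $l$th block of $\sum W_jV_k$.

First consider the terms with $\max(j,k)\le l+10$. Only those with $\max(j,k)\ge l-3$ contribute. Put the factor with the larger index in weighted $L^\infty$ and the other in weighted $L^2$. The total is at most $C\sum_{j\le l+10}2^{j/2}c_j$.

In the remaining terms $|j-k|\le2$, and we group $W_jV_k$ with $W_kV_j$. The symbol $a(\xi)=i\xi/J(\xi)$ is odd. Thus, in terms of the output frequency $\sigma$ and one input frequency $\xi$, the sum has the bilinear symbol $a(\xi)-a(\xi-\sigma)$. Localized to $|\sigma|\lesssim2^l$ and $|\xi|\simeq2^k$, this is $2^{l-k}$ times a uniformly smooth function of $(2^{-l}\sigma,2^{-k}\xi)$. Its kernel therefore has norm $O(2^{l-k})$ in $L^1$ with any fixed polynomial weight. These terms contribute at most $C\sum_{k\ge l}2^{l-k}2^{k/2}c_k$.

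After multiplication by $2^{-l/2}$, both sums are bounded by $C\sum_k2^{-|l-k|/2}c_k$. Now use \eqref{wLP} and Young's inequality.

(b) With $\zeta=J^{-1}z$, the pairing equals $-\la B\cdot\nabla\zeta,J\zeta\ra$. Write $J=\Lambda+k_1*$, where $k_1$ is even and $|\nabla k_1|\lesssim\la x\ra^{-4}$. Symmetrizing and integrating by parts, we bound the two contributions by constants times
\[
\iint\frac{|\zeta(x)-\zeta(y)|^2|B(x)-B(y)|}{|x-y|^4},\qquad
\iint|\zeta(x)\zeta(y)|\,|B(x)-B(y)|\,|\nabla k_1(x-y)| .
\]
Each is at most $C\|\nabla B\|_{L^\infty}\|\zeta\|_{H^{1/2}}^2$.
\end{proof}

\subsection{Rescaled solutions}
Recall that $\Lambda^\ka f(x)=c_\ka\int(f(x)-f(x-y))|y|^{-2-\ka}dy$. Put $k_0(y)=c_\ka(1-\chi(y))|y|^{-2-\ka}$ and
\[
\cA f=\Lambda^\ka f+k_0*f=c_\ka\int\chi(y)\frac{f(x)-f(x-y)}{|y|^{2+\ka}}dy+\|k_0\|_{L^1}f .
\]
The operator $\cA$ has range $2$. Its symbol is smooth of order $\ka$, is comparable to $J^\ka$, and differs from $J^\ka$ by a bounded function.

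Let $r\le\ell\le1/2$, $\tau=r^\ka$, $R=\ell/r$ and $\nu=R^{-\ka}$. Let $X$ be any trajectory of the smooth field $\nabla^\perp(\Lambda^{-1}-\ell J(\ell D)^{-1})\theta$. This field has spectrum in $B_{2/\ell}$. Summing dyadic blocks, and using the $L^2$ norm for the lowest ones, we get
\begin{equation}\label{sweep}
|X'|\lesssim M\log(1/r).
\end{equation}
A \emph{rescaled solution} is a function
\[
\Theta(x,t)=\frac\tau\ell\,\theta\big(X(t_1+\tau t)+\ell x,\ t_1+\tau t\big).
\]
It satisfies
\begin{equation}\label{resc}
\partial_t\Theta+u\cdot\nabla\Theta+\nu\cA\Theta=\nu F,\qquad u=\nabla^\perp J^{-1}\Theta+b,\qquad F=k_0*\Theta,
\end{equation}
where $b$ is $\nabla^\perp(\Lambda^{-1}-J^{-1})\Theta$ minus its value at $x=0$. Both $b$ and $F$ are smooth in $x$ and continuous in $t$.

Let $h$ be bounded, smooth in $x$ and $C^1$ in $t$. Put $W=\Theta-h$ and $g=\nu F-\partial_th-u\cdot\nabla h-\nu\cA h$. Then for convex $\Phi\in C^{1,1}$,
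\begin{equation}\label{rel}
\partial_t\Phi(W)+\dv(u\Phi(W))+\nu\Phi'(W)\cA W\le\Phi'(W)g
\end{equation}
in the sense of \eqref{entropy}. To see this, apply \eqref{entropy} to $\Phi(\cdot-k)$ with the test function $\varphi\,\varrho(k-h)$, where $\varrho\ge0$ is a mollifier, and integrate in $k$. This gives \eqref{rel} for $\varrho*\Phi$, and we let $\varrho$ tend to the Dirac mass.

We shall work under the hypothesis
\begin{equation}\label{H}
|\Theta(x,t)-\Theta(y,t)|\le\gamma(1+|x-y|)^\alpha\qquad(x\in B_{2L},\ y\in\R^2),
\end{equation}
where $L\ge32$ and $\gamma\le1$. The kernels that produce $\nabla^nb$ and $\nabla^nF$ from $\Theta$, $n\ge1$, have mean zero and are $O(\la x\ra^{-3})$. Hence \eqref{H} gives $|\nabla^nb|+|\nabla^nF|\lesssim\gamma$ on $B_{2L}$ for $1\le n\le3$, and $|b|\lesssim\gamma\la x\ra^2$ everywhere. Writing $F(x)-F(y)$ as an integral against a difference of translates of $k_0$, we also obtain $|F(x)-F(y)|\lesssim\gamma|x-y|^\alpha$ for $x\in B_{2L}$ and all $y$.

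For a function $f$ with mean $f_L$ over $B_L$, define the truncation
\[
f^\sharp=f_L+\chi(x/L)(f-f_L).
\]
Any concave modulus for $f$ on $B_{2L}$ is, up to a constant, a modulus for $f^\sharp$ on $\R^2$. For $b$ we write $b=\nabla^\perp\psi_b$ with $\psi_b(0)=0$, and set $b^\sharp=\nabla^\perp(\chi(x/L)\psi_b)$ instead. Since $b(0)=0$, we have on $\R^2$
\begin{equation}\label{trunc}
\begin{gathered}
[F^\sharp]_\alpha+\|\nabla F^\sharp\|_{C^1}+\|\nabla b^\sharp\|_{C^1}\lesssim\gamma,\\
|b-b^\sharp|+|F-F^\sharp|\lesssim\gamma\la x\ra^2\,1_{\{|x|\ge L\}} .
\end{gathered}
\end{equation}

\subsection{A local maximum estimate}
From now on $p=4/\ka$.
\begin{lemma}\label{lem:DG}
Let $\Theta$ be a rescaled solution on $[-2,0]$, let $W$ and $g$ be as in \eqref{rel}, and let $K\ge2$. Suppose that $|W|\le a$ on $B_{4K}\times[-2,0]$, and that $|g|+a|u|/K\le g_1+g_2$ on $\mathcal Q=B_{2K}\times[-2,0]$, with $g_1,g_2\ge0$. Then on $B_K\times[-1,0]$,
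\[
|W|\lesssim R\|W\|_{L^2(\mathcal Q)}+R^{2/p}\|g_1\|_{L^p(\mathcal Q)}+\|g_2\|_{L^\infty(\mathcal Q)}+\nu a/K .
\]
\end{lemma}
\begin{proof}
We bound $W$ from above; the lower bound is symmetric. Let
\[
\Psi=a(1-\chi(x/K))+C(t+2)\big(\|g_2\|_{L^\infty}+\nu a/K\big).
\]
For $k\ge0$ let $w_k=(W-\Psi-k)_+$ on $B_{4K}$, extended by zero. It vanishes outside $B_{2K}$. Since $\cA$ has range $2$ and its kernel is nonpositive off the diagonal,
\[
\la\cA(W-\Psi-k),w_k\ra\ge\la\cA w_k,w_k\ra,\qquad \cA(\Psi+k)\ge-C'a/K .
\]
Apply \eqref{rel} with $h+\Psi$ in place of $h$. If $C$ is large, we get
\[
\frac d{dt}\|w_k\|^2+c\nu\|\Lambda^{\ka/2}w_k\|^2\lesssim\int g_1w_k .
\]
Dilating space by the factor $R$ turns $\nu$ into $1$ and produces the powers of $R$ in the statement. So let $\nu=1$.

Take levels $k_n=k(1-2^{-n})$ and times $T_n=-1-2^{-n}$, and put
\[
Y_n=k^{-2}\Big(\sup_{t\ge T_n}\|w_{k_n}\|^2+\int_{T_n}^0\|\Lambda^{\ka/2}w_{k_n}\|^2dt\Big),\qquad n\ge1 .
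\]
With $q=2+\ka$, Sobolev's inequality bounds the $L^q_{x,t}$ norm of $w_{k_n}$ on $\{t\ge T_n\}$ by $CkY_n^{1/2}$. Hence the set $\{w_{k_{n+1}}>0,\ t\ge T_n\}$ has measure at most $C^nY_n^{q/2}$. The energy inequality, averaged over the starting time, and H\"older's inequality give
\[
Y_{n+1}\le C^n\Big(Y_n^{q/2}+k^{-1}\|g_1\|_{L^p}Y_n^{\frac q2(1-\frac1p)}\Big).
\]
Both exponents exceed $1$. Let $k=C_1(\|w_0\|_{L^2(\mathcal Q)}+\|g_1\|_{L^p(\mathcal Q)})$. The same energy inequality and Chebyshev's inequality show that $Y_1$ is as small as we wish if $C_1$ is large. Therefore $Y_n\to0$, which means $W\le\Psi+k$ for $t\ge-1$.
\end{proof}

\section{Proof of Theorem \ref{thm:back}}
Fix $x\in B(x_0,d/2)$ and $t\in[t_0-\tau,t_0]$. Let $\Theta$ be the rescaled solution on $[-4,0]$ with $t_1=t_0$ and with $X$ passing through $(x,t)$. Put $L=r^{-\eta}$. For small $r$ we have $R_0\le R\le1/r$. By \eqref{sweep} and the bound on $\ell$, the ball $B_{2L}$ corresponds at all times to a subset of $B(x_0,d)$. Fix an even $N\ge6$ with $\eta(N-4)\ge3$, so that
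\begin{equation}\label{LN}
L^{4-N}\le R^{-3}.
\end{equation}
Write $S=\chi(D/R)$ and $P=1-S$. Hypothesis \eqref{hypa} becomes \eqref{H}. Hypothesis \eqref{hypb}, together with \eqref{H} and \eqref{LN} for the region outside $B_{2L}$, gives
\begin{equation}\label{Hb}
\|mP\Theta(t)\|\lesssim\mu/R,\qquad -4\le t\le0 .
\end{equation}
Hypothesis \eqref{hypc} gives, for $\Theta_0=\Theta(0)^\sharp$ and all $x,y\in\R^2$,
\begin{equation}\label{Hc}
|\Theta_0(x)-\Theta_0(y)|\lesssim\ep R^{-1}(1+R|x-y|)^{1-\ka}.
\end{equation}
Note that $\gamma R^{-\ka/2}\le\ep\le\gamma\le\mu$. We assume throughout that $\gamma_0$ is small.

We compare $\Theta$ with the solution of the \emph{final} value problem
\begin{equation}\label{heq}
\partial_th+B\cdot\nabla h+\nu\cA Sh=\nu F^\sharp,\qquad B=\nabla^\perp J^{-1}h+b^\sharp,\qquad h(0)=S\Theta_0 .
\end{equation}
Here $\nu\cA S$ is convolution with a kernel bounded in $L^1$ uniformly in $R$, so it does not obstruct solving backward.

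\begin{lemma}\label{lem:h}
Problem \eqref{heq} has a solution on $[-4,0]$, smooth in $x$. With $f=\nu\cA Ph$, it satisfies
\begin{gather*}
\|\nabla h\|_{L^\infty}\lesssim\ep,\qquad\|\nabla B\|_{L^\infty}\lesssim\gamma,\qquad|B|\lesssim\gamma\la x\ra,\\
\|f\|_{L^\infty}+R^{1/2}\|mf\|_{H^{-1/2}}\lesssim\ep/R .
\end{gather*}
\end{lemma}
\begin{proof}
Up to functions of $t$ alone, the data and the source lie in $H^\infty$. The usual energy method for the inviscid equation gives a solution for as long as $\nabla h$ and $\nabla B$ stay bounded. Let
\[
\cH=R^{1-\alpha}[h]_\alpha+R^{-\alpha}[\nabla h]_\alpha .
\]
Then
\begin{equation}\label{hblocks}
2^j\|\Delta_jh\|_{L^\infty}\lesssim\cH\min\{(2^j/R)^{1-\alpha},(R/2^j)^\alpha\}.
\end{equation}
Summing over $j$ and using \eqref{trunc}, we find
\[
\|\nabla h\|_{L^\infty}+\|\nabla^\perp J^{-1}h\|_{L^\infty}\lesssim\cH,\qquad
\|\nabla B\|_{L^\infty}+R^{-\alpha}[\nabla B]_\alpha\lesssim\cH+\gamma .
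\]
By \eqref{Hc}, $\|\Delta_j\Theta_0\|_{L^\infty}\lesssim\ep R^{-1}(1+2^{-j}R)^{1-\ka}$, and so $\cH(0)\lesssim\ep$. The source contributes at most $CR^{1-\alpha}\nu\gamma=C\gamma R^{-\ka/2}\lesssim\ep$. The H\"older estimates for the transport equations satisfied by $h$ and $\nabla h$ therefore give
\[
\cH(t)\lesssim\ep+\int_t^0(1+\cH)\cH\,dt' .
\]
Hence $\cH\lesssim\ep$ on $[-4,0]$. Finally, $f$ has spectrum in $|\xi|\ge R$, and by \eqref{hblocks},
\[
\|\Delta_jf\|_{L^\infty}\lesssim(R/2^j)^{1+\alpha-\ka}\ep/R .
\]
Since $\|m\Delta_jf\|_{H^{-1/2}}\lesssim2^{-j/2}\|\Delta_jf\|_{L^\infty}$ for $2^j\gtrsim1$, the bounds on $f$ follow.
\end{proof}

Put $W=\Theta-h$, $\psi=J^{-1}W$, $v=\nabla^\perp\psi$ and $e=b-b^\sharp$. Then $u=v+B+e$, and
\begin{equation}\label{Weq}
\partial_tW+u\cdot\nabla W+\nu\cA W=-v\cdot\nabla h-f+G,\qquad G=\nu(F-F^\sharp)-e\cdot\nabla h .
\end{equation}
The functions $e$ and $G$ vanish on $B_L$ and are $O(\gamma\la x\ra^2)$. At the final time,
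\[
W(0)=P\Theta_0+(\Theta(0)-\Theta_0).
\]
The first term is $O(\ep/R)$ and has spectrum in $|\xi|\ge R$. The second vanishes on $B_L$ and is $O(\gamma\la x\ra^\alpha)$. By \eqref{LN},
\begin{equation}\label{final}
R^{1/2}\|mW(0)\|_{H^{-1/2}}\lesssim\ep/R .
\end{equation}

We claim that
\begin{equation}\label{Wbd}
|W(x,t)|\lesssim\gamma\la x\ra\qquad(-4\le t\le0).
\end{equation}
Let $Z(t)=\|\la x\ra^{-1}W(t)\|_{L^\infty}$, and let $\varphi\in C_c^\infty(B_1)$ have integral one. By \eqref{H} and Lemma \ref{lem:h}, $Z\lesssim\gamma+|\int W\varphi|$. Also $\|v\|_{L^2(B_1)}\lesssim Z$. Testing \eqref{Weq} with $\varphi$ gives
\[
\Big|\frac d{dt}\int W\varphi\Big|\lesssim Z^2+Z+\gamma .
\]
As $|\int W(0)\varphi|\lesssim\gamma$, the claim follows from Gronwall's inequality when $\gamma_0$ is small. By \eqref{LN} and \eqref{Wbd},
\begin{equation}\label{tails}
\|meW\|+\|mG\|\lesssim\gamma R^{-3}\le\ep R^{-2}.
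\end{equation}

The next lemma localizes the two conservation laws. Let $z=mW$ and $q(\xi)=J(\xi)/R$, and put
\[
E_0=\int|\hat z|^2d\xi,\qquad E_1=\int q^{-1}|\hat z|^2d\xi=R\|z\|_{H^{-1/2}}^2,\qquad E=E_0+E_1 .
\]

\begin{lemma}\label{lem:two}
Let $\mathcal R=(\gamma+\nu)E+\ep R^{-1}E^{1/2}$. In the sense of distributions on $(-4,0)$,
\begin{equation}\label{two}
\tfrac12E_0'+\int q^\ka|\hat z|^2d\xi\le C\mathcal R,\qquad
\Big|\tfrac12E_1'+\int q^{\ka-1}|\hat z|^2d\xi\Big|\le C\mathcal R .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{conj}, the operator $\nu m\cA m^{-1}-q(D)^\ka$ has norm $O(\nu)$ on $L^2$ and on $H^{-1/2}$. This accounts for the dissipation in both inequalities.

For the first inequality, use \eqref{rel} with $\Phi(s)=s^2/2$ and the weight $m^2$. We have $|\nabla m|\lesssim m\la x\ra^{-1}$ and $\|mv\|\lesssim\|z\|$. Together with \eqref{Wbd} and Lemma \ref{lem:h}, this gives
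\[
\Big|\int W^2(v+B)\cdot\nabla m^2\Big|+\Big|\int m^2W\,v\cdot\nabla h\Big|\lesssim\gamma E_0 .
\]
The terms containing $e$, $G$ and $f$ are $O(\ep R^{-1}E_0^{1/2})$, by \eqref{tails} and Lemma \ref{lem:h}.

For the second inequality let $\zeta=J^{-1}z$. Since $z\in L^\infty_tL^2$ and $\partial_tz\in L^2_tH^{-1}$, the function $E_1$ is absolutely continuous and $\frac12E_1'=R\la\partial_tW,m\zeta\ra$. By \eqref{conj},
\begin{equation}\label{Y}
\nabla(m\zeta)=m^2\nabla\psi+Y,\qquad
\|\la x\ra m^{-1}Y\|_{H^{1/2}}+\|m\psi\|_{H^{1/2}}\lesssim\|z\|_{H^{-1/2}} .
\end{equation}
We take the terms of \eqref{Weq} in turn.

Because $\nabla\psi\cdot v=0$, Lemma \ref{lem:bil}(a), \eqref{Wbd} and \eqref{Y} give
\[
|\la v\cdot\nabla W,m\zeta\ra|=\Big|\int Y\cdot vW\Big|\lesssim\gamma\|z\|_{H^{-1/2}}^2 .
\]

Next, $mB\cdot\nabla W=B\cdot\nabla z-(B\cdot\nabla m/m)z$. The function $B\cdot\nabla m/m$ has $W^{1,\infty}$ norm $O(\gamma)$, so multiplication by it has norm $O(\gamma)$ on $H^{-1/2}$. With Lemma \ref{lem:bil}(b), we get $|\la B\cdot\nabla W,m\zeta\ra|\lesssim\gamma\|z\|_{H^{-1/2}}^2$.

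Two integrations by parts give
\[
\int m\zeta\,v\cdot\nabla h=-\int\psi\,\nabla^\perp(m\zeta)\cdot\nabla h
=\frac12\int\psi^2\,\nabla^\perp m^2\cdot\nabla h-\int\psi\,Y^\perp\cdot\nabla h ,
\]
and this is $O(\gamma\|z\|_{H^{-1/2}}^2)$ by \eqref{Y}.

After multiplication by $R$, these three terms are $O(\gamma E_1)$. The term containing $f$ is $O(\ep R^{-1}E_1^{1/2})$ by Lemma \ref{lem:h}. The terms containing $e$ and $G$ are at most $CR\|\zeta\|_{H^1}(\|meW\|+\|mG\|)\lesssim\ep R^{-1}E_0^{1/2}$.
\end{proof}

We now prove the localized form of \eqref{idea}. Letting $\omega$ increase with time makes it coercive.

\begin{lemma}\label{lem:carl}
Let $\omega_0\ge3$, and suppose that $\omega_0(\gamma+\nu)$ is small enough in terms of $\ka$ and $N$. Then
\begin{equation}\label{carl}
\sigma:=R\sup_{-2\le t\le0}\|mW(t)\|\lesssim e^{-\omega_0^\ka/2}\mu+C(\omega_0)\ep .
\end{equation}
\end{lemma}
\begin{proof}
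Let $\omega(t)=\omega_0(2+t/4)$, so that $\omega_0\le\omega\le2\omega_0$ on $[-4,0]$. Choose a Lebesgue point $s_0\in(-4,-7/2)$ of $E_0$, and put $\Omega(t)=2\int_{s_0}^t\omega^\ka$. By Lemma \ref{lem:two},
\[
\frac d{dt}\big[e^\Omega(\omega E_1-E_0)\big]\ge e^\Omega\int\Big[\frac{\omega_0}{4q}+2\Big(\frac\omega q-1\Big)(\omega^\ka-q^\ka)\Big]|\hat z|^2d\xi-C\omega_0e^\Omega\mathcal R .
\]
The one-sided inequality for $E_0$ has the direction needed here. Both terms in the square bracket are nonnegative. The first is at least $1/(4q)$, and it is at least $1/16$ when $q\le4\omega_0$. When $q\ge4\omega_0$, the second is at least $1-2^{-\ka}$. So the integral is at least $cE$, with $c$ independent of $\omega_0$.

We absorb $C\omega_0(\gamma+\nu)E$, apply Young's inequality to the rest of $\mathcal R$, and integrate from $s_0$ to $0$. At the final time we discard $-E_0$ and use \eqref{final}. This gives
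\[
c\int_{s_0}^0e^\Omega E\,dt\le\big(E_0-\omega E_1\big)(s_0)+C(\omega_0)\ep^2R^{-2}.
\]
The symbol $1-\omega/q$ is at most $1$, and it is positive only when $q>3$, where the symbol of $P$ equals $1$. So the first term on the right is at most $\|Pz(s_0)\|^2$. By \eqref{Hb}, Lemma \ref{lem:h} and \eqref{Wbd},
\[
\|Pz\|\le\|mP\Theta\|+\|mPh\|+\|[S,m]W\|\lesssim(\mu+\ep+\gamma)/R\lesssim\mu/R .
\]
Since $\Omega\ge\omega_0^\ka$ on $[-3,0]$, we conclude that
\[
R^2\int_{-3}^0E\,dt\lesssim e^{-\omega_0^\ka}\mu^2+C(\omega_0)\ep^2 .
\]
Integrate the first inequality in \eqref{two} and average over starting times in $[-3,-2]$. This gives \eqref{carl} for almost every $t$, and weak continuity gives it for every $t$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:back}.}
We apply Lemma \ref{lem:DG} with $K=2$ and $a=C\gamma$. On $B_4$ we have $g=-v\cdot\nabla h-f$ and $u=v+B$. So we may take $g_1=C\gamma|v|$ and $g_2=C(\gamma^2+\ep)$. By \eqref{Wbd} and \eqref{carl},
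\[
\|v\|_{L^p(B_4)}\lesssim\|mW\|_{L^p}\lesssim\gamma^{1-2/p}(\sigma/R)^{2/p}\lesssim R^{-2/p}(\gamma+\sigma).
\]
The powers of $R$ cancel, and we obtain $|W|\lesssim\sigma+\gamma^2+\ep+\nu\gamma$ on $B_2\times[-1,0]$. Since $\|\nabla h\|_{L^\infty}\lesssim\ep$, it follows that for $-1\le t\le0$ and $R'\ge R$,
\[
\osc_{B_1}\Theta(t)+R\,\|(1-\chi(D/R'))\Theta(t)\|_{L^2(B_1)}
\lesssim\big(e^{-\omega_0^\ka/2}+C(\omega_0)R_0^{-\ka/2}+\gamma_0\big)\mu .
\]
For the second term we used \eqref{carl} and the fact that $\chi(D/R')$ is bounded on $L^2(m^2dx)$ uniformly in $R'\ge1$.

Choose $\omega_0$ large in terms of $\delta$. Then choose $R_0$ large and $\gamma_0$ small, so that Lemma \ref{lem:carl} applies and the left side above is at most $\delta\mu$. In the original variables this is \eqref{concl}. \qed

\section{Proof of Main Result}
Iterating Theorem \ref{thm:back} will make the oscillation small at one dissipative scale. We first show that such smallness implies regularity. These forward estimates follow the usual scheme of comparison with the linear equation.

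\begin{lemma}\label{lem:fwd}
There is $C_1=C_1(\ka)$ with the following property. For every $\rho\in(0,1)$ there are $L\ge32$ and $\ep_*\in(0,1)$ such that, if a rescaled solution with $R=\nu=1$ satisfies \eqref{H} on $[-3,0]$ with $\gamma\le\ep_*$, then
\[
|\Theta(x,0)-\Theta(y,0)|\le C_1\gamma(\rho+|x-y|)\qquad(x,y\in B_1).
\]
\end{lemma}
\begin{proof}
Let $h$ solve $\partial_th+\cA h=F^\sharp$ with $h(-3)=\Theta(-3)^\sharp$. The kernel of $e^{-t\cA}$ is nonnegative. It has bounded moments of every order for $0\le t\le3$, and it lies in a bounded set of Schwartz functions for $1\le t\le3$. So \eqref{H} and \eqref{trunc} give $\|\nabla h\|_{L^\infty}\lesssim\gamma$ on $[-2,0]$, with a constant independent of $L$.

Let $\bar\Theta(t)$ be the mean of $\Theta$ over $B_1$. The function $W=\Theta-h$ satisfies
\[
\partial_tW+\cA W=-\dv\big(u(\Theta-\bar\Theta)\big)+F-F^\sharp .
\]
Both $F-F^\sharp$ and $W(-3)$ vanish on $B_L$ and are $O(\gamma\la x\ra^2)$. Moreover $|\Theta-\bar\Theta|\lesssim\gamma\la x\ra$ and $\|u\|_{L^p(B(y,1))}\lesssim\gamma\la y\ra^2$. Let $\varrho_s$ be a compactly supported mollifier of width $s\le1$. Duhamel's formula gives
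\begin{equation}\label{weak}
|\varrho_s*W|\le C\gamma L^{-2}+C(L,s)\gamma^2\qquad\text{on }B_{L/2}\times[-3,0].
\end{equation}
For $t\ge-2$, the oscillation of $W$ on unit balls centered in $B_{L/2}$ is $O(\gamma)$. So \eqref{weak} with $s=1$ shows that $|W|\lesssim\gamma$ on $B_{L/2}\times[-2,0]$, provided $\gamma$ is small in terms of $L$.

On $B_L$, inequality \eqref{rel} holds with $g=-u\cdot\nabla h$. Take $\Phi(w)=w^2/2$ and the test function $\varphi^2$, where $\varphi\in C_c^\infty(B_{L/2-2})$ equals $1$ on $B_{L/4}$. This yields
\[
\int_{-2}^0\|\varphi W\|_{H^{\ka/2}}^2dt\le C(L)\gamma^2 .
\]
Combining this with \eqref{weak}, we get
\[
\|W\|_{L^2(B_{L/8}\times[-2,0])}\le\gamma\big(CL^{-1}+C(L)s^{\ka/2}+C(L,s)\gamma\big).
\]
Apply Lemma \ref{lem:DG} with $K=L/16$, $a=C\gamma$, $g_1=C\gamma|u|$ and $g_2=0$. It gives a bound of the same form for $|W|$ on $B_1\times[-1,0]$. Choose $L$ large, then $s$ small, then $\ep_*$ small, so that $|W|\le\rho\gamma$ there. The bound on $\nabla h$ finishes the proof.
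\end{proof}

\begin{lemma}\label{lem:eps}
There is $\ep_*=\ep_*(\ka)>0$ with the following property. Let $r$ be small in terms of $\ka,\eta,M,t_0$, and let $d=r^{\ka-2\eta}$. Suppose that for $t\in[t_0-4r^\ka,t_0]$, $x\in B(x_0,d)$ and $y\in\R^2$,
\begin{equation}\label{small}
|\theta(x,t)-\theta(y,t)|\le\ep_*r^{1-\ka}(1+|x-y|/r)^\alpha .
\end{equation}
Then $(x_0,t_0)$ is regular, with bounds depending only on $\ka,\eta,r,M$.
\end{lemma}
\begin{proof}
Fix $\rho$ with $\rho^\ka\le1/7$ and $2(C_1+1)\rho^{\alpha-\alpha'}\le1$. Take $L$ and $\ep_*$ from Lemma \ref{lem:fwd}, and put $r_i=\rho^ir$. We claim that
\begin{equation}\label{camp}
|\theta(x,t)-\theta(y,t)|\le\ep_*r^{1-\ka}\rho^{i\alpha'}(1+|x-y|/r_i)^\alpha
\end{equation}
for all $y$, and for $(x,t)$ in a decreasing sequence of cylinders that contain $B(x_0,d/2)\times[t_0-r^\ka/2,t_0]$.

The case $i=0$ is \eqref{small}. Assume \eqref{camp} for some $i$. Rescale with $\ell=r_i$, along the trajectory that ends at the point under consideration. Then \eqref{H} holds with $\gamma=\ep_*\rho^{i(\alpha'+\ka-1)}\le\ep_*$. In the rescaled variables, Lemma \ref{lem:fwd} controls increments over distances $s<1$, and \eqref{H} controls those over distances $s\ge1$. In both cases the increment is at most
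\[
2(C_1+1)\gamma(\rho+s)^\alpha\le\gamma\rho^{\alpha'}(1+s/\rho)^\alpha .
\]
This is \eqref{camp} for $i+1$. The step shortens the time interval by $3r_i^\ka$. By \eqref{sweep}, it reduces the radius by at most $2Lr_i+CMr_i^\ka\log(1/r_i)$. These losses add up to at most $\frac72r^\ka$ and $d/2$ respectively, which proves the claim. Taking $r_i\simeq|x-y|$, we see that $\theta$ is bounded in $C^{\alpha'}$ on the limiting cylinder.

The rest is a local form of the bootstrap in \cite{CW}. Suppose that $\theta$ is bounded in the H\"older--Zygmund space $C^\sigma$, $\sigma\ge\alpha'$, on some cylinder. Since $\theta\in L^\infty_tL^2$, the same is true of $u$ on a smaller ball. Let $\varphi$ be a cutoff supported in that ball. By truncating the stream function, choose a divergence free field $\tilde u\in L^\infty_tC^\sigma(\R^2)$ that equals $u$ on the support of $\varphi$. Then $\vartheta=\varphi\theta$ solves
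\[
\partial_t\vartheta+\tilde u\cdot\nabla\vartheta+\Lambda^\ka\vartheta=\theta u\cdot\nabla\varphi+[\Lambda^\ka,\varphi]\theta .
\]
The right side is in $L^\infty_tC^\sigma(\R^2)$. Indeed, the kernel of the commutator is integrable because $\ka<1$, and the part of $\theta$ away from the support of $\varphi$ contributes a smooth function. Bony's decomposition gives, for $j\ge1$,
\[
\big\|\big(\partial_t+(\chi(2^{-j}D)\tilde u)\cdot\nabla+\Lambda^\ka\big)\Delta_j\vartheta\big\|_{L^\infty}\le C2^{-j(\sigma+\alpha'-1)} .
\]
At a point where $|\Delta_j\vartheta|$ attains its maximum, one has
\[
\operatorname{sgn}(\Delta_j\vartheta)\,\Lambda^\ka\Delta_j\vartheta\ge c2^{j\ka}\|\Delta_j\vartheta\|_{L^\infty};
\]
see \cite{WZ} or \cite[Lemma 2.1]{Li}. Hence, after any positive waiting time, $\vartheta$ is bounded in $C^{\sigma+\alpha'+\ka-1}=C^{\sigma+\ka/4}$. Repeating this with summable losses of radius and time, we bound all space derivatives on a fixed cylinder.
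\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:main}.}
We choose the parameters in the following order. Fix $0<\eta\le\ka/4$ with $(\ka-2\eta)\beta>1-\ka$. Fix $\lambda$ with $(\lambda/2)^{\ka/2}\ge2$, and put $\delta=1/(4\lambda^2)$. Take $\gamma_0$ and $R_0$ from Theorem \ref{thm:back} and $\ep_*$ from Lemma \ref{lem:eps}. Set
\[
\gamma=\min\{\gamma_0,\ep_*/R_0\},\qquad\ep_0=\tfrac12\gamma R_0^{-\ka/2}.
\]
These numbers depend only on $\ka$ and $\beta$. Let
\[
r_j=\lambda^{-j}r_0,\qquad\tau_j=r_j^\ka,\qquad d_j=r_j^{\ka-2\eta},\qquad\ell_j^*=2M\tau_j/\gamma .
\]
Then $4\tau_{j+1}\le\tau_j$ and $d_{j+1}\le d_j/2$. Choose $r_0$ so small that Theorem \ref{thm:back} and Lemma \ref{lem:eps} apply at every $r_j$, and so that for all $j$
\[
d_j\le\rho_0,\qquad\ell_j^*\ge R_0r_j,\qquad C_0(2d_j)^\beta\le\ep_0r_j^{1-\ka}.
\]
By \eqref{slice}, hypothesis \eqref{hypc} then holds at every scale $r_j$.

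Call a pair $(\ell,\mu)$ \emph{admissible at level $j$} if $R_0r_j\le\ell\le\ell_j^*$, $\mu\ge\gamma$, and \eqref{hypa} and \eqref{hypb} hold with $r=r_j$. Suppose that $(\ell,\mu)$ is admissible at level $j$, and let $\ell/(2\lambda)\le\ell'\le\ell$. The second estimate in \eqref{concl} gives \eqref{hypb} at level $j+1$, for the length $\ell'$ and with the constant
\begin{equation}\label{mustep}
2\lambda\cdot\lambda^{1-\ka}\delta\mu\le\mu/2 .
\end{equation}

\emph{Step 1: reduction of $\mu$.} For $\ell=\ell_j^*$, inequality \eqref{hypa} follows from $|\theta|\le M$ alone. The same bound shows that $(\ell_0^*,CMr_0^{\ka-1})$ is admissible at level $0$. Since $\ell_{j+1}^*=\lambda^{-\ka}\ell_j^*$, it follows from \eqref{mustep} that if $(\ell_j^*,\mu)$ is admissible at level $j$, then $(\ell_{j+1}^*,\max\{\gamma,\mu/2\})$ is admissible at level $j+1$. After finitely many steps, $\mu=\gamma$.

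\emph{Step 2: reduction of $\ell/r$.} Suppose that $(\ell,\gamma)$ is admissible at level $j$, and put
\[
\ell'=\max\{\ell/(2\lambda),\,R_0r_{j+1}\}.
\]
Then $\hat\ell=\ell'/\ell$ lies in $[1/(2\lambda),1/\lambda]$, and so $\ell'\le\ell_{j+1}^*$. We claim that $(\ell',\gamma)$ is admissible at level $j+1$. By \eqref{mustep}, only \eqref{hypa} needs to be checked. Put $s=|x-y|/\ell$. In units of $\gamma\ell/\tau_j$, the required bound is
\[
\lambda^\ka\hat\ell(1+s/\hat\ell)^\alpha=\lambda^\ka\hat\ell^{\ka/2}(\hat\ell+s)^\alpha\ \ge\ \max\{1/(2\lambda),\,2s^\alpha\}.
\]
If $s\ge1$, then \eqref{hypa} at level $j$ bounds the increment by $(1+s)^\alpha\le2s^\alpha$. If $s<1$, then the first estimate in \eqref{concl} bounds it by $\delta\le1/(2\lambda)$. This proves the claim.

Each application of Step 2 halves the ratio $\ell/r_j$, until that ratio reaches $R_0$. So $(R_0r_j,\gamma)$ is admissible at some finite level $j$. At that level \eqref{hypa} gives
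\[
|\theta(x,t)-\theta(y,t)|\le\gamma R_0\,r_j^{1-\ka}(1+|x-y|/r_j)^\alpha,
\]
which implies \eqref{small}. By Lemma \ref{lem:eps}, the point $(x_0,t_0)$ is regular. Both $r_0$ and the number of steps depend only on the quantities listed in the theorem. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{cor:equiv}.}
Clearly (i) implies (ii), and (ii) implies (iii), (iv) and (v). A function in $C^\sigma$ with $\sigma>1-\ka$, or in $H^{2-\ka}$, is locally a limit of smooth functions in $C^{1-\ka}$. Its $C^{1-\ka}$ seminorm on $B(x_0,\rho_0)$ therefore tends to zero with $\rho_0$. So (iii) and (iv) each give \eqref{slice} with $C_0=0$. Under (v), the same remark applies to $Q$, and the remainder is covered by the last term in \eqref{slice}. Theorem \ref{thm:main} gives (i) in each case. If $\ka>1/2$, we may take $\beta=1$ and $Q$ constant. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{cor:blow}.}
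The first assertion is the equivalence of (i) and (ii). If the second fails, then \eqref{slice} holds at $t_0=T$ for every $x_0$, with $\beta=1/\ka$, $C_0=0$ and a common $\rho_0$. By the uniformity in Theorem \ref{thm:main}, $\theta$ is bounded in $C^2(\R^2)$ on an interval $[T-\rho,T)$. Together with the $L^2$ bound, this bounds $\nabla u$ there. The standard inequality
\[
\frac d{dt}\|\theta\|_{H^3}\lesssim\big(\|\nabla u\|_{L^\infty}+\|\nabla\theta\|_{L^\infty}\big)\|\theta\|_{H^3}
\]
then continues the solution beyond $T$, which is a contradiction. \qed

\end{document}
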